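# Degrees and Galois groups of Hadamard maps, with a proof of Owen's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clarke, Dewar, Gallet, Grasegger, Green Tripp and Smith proved that a dominant, generically finite Hadamard map of two linear spaces has degree equal to the flip product of their matroids. We count the general fibre of every Hadamard map, dominant or not. Under connectivity hypotheses, we show that a non-dominant map is birational outside three explicit families, and we determine the Galois group of a primitive dominant map. As an application, we prove Owen's 1991 conjecture that no 3-connected minimally rigid graph is solvable by radicals.

## 1. Introduction

### Notation

Let $|E|=n$. Vectors in $\mathbb C^E$ are multiplied and divided coordinatewise, and $\perp$ refers to $\langle a,b\rangle=\sum a_eb_e$. A vector is *injective* if its coordinates are distinct. Put $\mathbb T=(\mathbb C^*)^E/\mathbb C^*$.

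Let $U,V\subset\mathbb C^E$ be subspaces of dimensions $r,s$, with loopless matroids $M=M(U)$ and $N=M(V)$. Put $X=\mathbb PU\cap\mathbb T$ and $Y=\mathbb PV\cap\mathbb T$. The *Hadamard map* is
$$f=f_{U,V}:X\times Y\to\mathbb T,\qquad (u,v)\mapsto uv .$$
Let $U\odot V\subset\mathbb C^E$ be the closure of the set of products. Let $d(U,V)$ be the size of the fibre over a general point **of the image** of $f$.

For $F\subset E$ put
$$\delta(F)=r_M(F)+r_N(F)-|F|,\qquad \lambda_M(F)=r_M(F)+r_M(F^c)-r .$$
Call $F$ *tight* if $\delta(F)=1$. The pair $(U,V)$ is

- *independent* if $\delta(F)\ge1$ for all nonempty $F$;
- *square* if it is independent and $r+s=n+1$;
- *primitive* if it is square and the only tight sets are $E$ and the singletons.

The sets on which the pair is independent form a matroid $M\odot N$. By Bernstein [1], this is the algebraic matroid of $U\odot V$. So $f$ is dominant and generically finite exactly for square pairs.

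A *common 2-separation* is a set $F$ with $|F|,|F^c|\ge2$ and $\lambda_M(F),\lambda_N(F)\le1$. Write $U\sim V$ if $U=\tau V$ for some $\tau\in\mathbb T$. Let $\mathrm{Pol}_k(\xi)$ be the span of $1,\xi,\dots,\xi^k$. Call $(U,V)$ a *Reed–Solomon (RS) pair* if $U\sim\mathrm{Pol}_{r-1}(\xi)$ and $V\sim\mathrm{Pol}_{s-1}(\xi)$ for the same injective $\xi$.

### Previous results

The flip product $M*N$ is the stable intersection number of the Bergman fan of $M$ with the negative of that of $N$. The main theorem of [4] gives
$$d(U,V)=M*N\quad\text{for square pairs.}\tag{1}$$
It counts the fibre over a general point of $\mathbb C^E$, so it returns $0$ whenever $f$ is not dominant.

To my knowledge, the non-dominant case has been settled only for special families:

- general spaces in large ambient dimension [2];
- $V=U^\perp$ with $M$ connected, where $d$ is the beta invariant $\beta(M)$ [14];
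- $U=V$ graphic, by Connelly [5], Jackson–Jordán [8], and finally Dewar–Grasegger–Schicho–Tewari–Warren [6].

Galois groups have been studied in the graphic case, for example for graphs built by adding vertices of degree two [12]. Owen [15] conjectured that no 3-connected minimally rigid (Laman) graph is solvable by radicals. This is known for planar graphs (Owen–Power [16]) and for $K_{3,3}$ [9].

### New results

**Theorem A (all pairs).** Let $(u,v)\in U\times V$ be general and put $L=uV+vU$. If $\dim L<r+s-1$, then $d(U,V)=\infty$. Otherwise put
$$U_0=\{u'\in U:u'V\subset L\},\qquad V_0=\{v'\in V:v'U\subset L\}.$$
Then $U_0\odot V_0$ is a linear space, and for any basis $J$ of its matroid,
$$d(U,V)=\big(M(U_0)|J\big)*\big(M(V_0)|J\big).$$

For square pairs $L=\mathbb C^E$, and this is (1).

**Theorem B (explicit degree).** Suppose that $M$, $N$ and $M\odot N$ are connected and that there is no common 2-separation. Then
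$$d(U,V)=\begin{cases}\binom{r+s-2}{r-1}&\text{if $(U,V)$ is an RS pair},\\ \beta(M)&\text{if }V\sim U^\perp,\\ 2&\text{if $V\sim U$ and neither case above holds},\\ 1&\text{otherwise.}\end{cases}$$

Thus $d$ is not determined by the matroids. If $M=N$ is uniform of rank 3 on six elements, the values $1$, $2$ and $6$ all occur. The graphic case of Theorem B is the theorem of [5, 8] that a 3-connected graph with connected rigidity matroid is globally rigid in the plane.

**Theorem C (Galois group).** Let $(U,V)$ be primitive, with $M$ and $N$ connected, and put $d=M*N$. The monodromy group of $f$ is

1. $S_{n-1}$ acting on $(r-1)$-subsets, if $(U,V)$ is an RS pair;
2. the Weyl group $W(D_{d/2})$ acting on $\{\pm e_i\}$, if $V\sim U$ and the pair is not RS;
3. the full symmetric group $S_d$ otherwise.

**Theorem D.** Let $G$ be a Laman graph with at least four vertices and with $c(G)$ complex realisations up to isometry.

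1. If $G$ is 3-connected, then its generic realisations are not solvable by radicals in the squared edge lengths.
2. If the only proper Laman subgraphs of $G$ are single edges, then monodromy acts on the realisations as $S_{c(G)}$.

Part 1 is Owen's conjecture. By the reduction in [9], it also proves the Jackson–Owen conjecture that a rigid 3-connected graph is solvable by radicals if and only if it is globally rigid.

All results are over $\mathbb C$. I do not classify the cases excluded by the hypotheses of Theorems B and C.

**Sources of ideas.** The use of the Gauss map in Theorem A follows [5, 7]. Lemma 1 is the Petri map computation of Brill–Noether theory. Irreducibility statements related to Proposition 4(c) appear in [10, 18]. The reflections in Section 4 are inspired by Krämer's work on Gauss maps and Weyl groups [11]. Step 2 of Proposition 8 is a relative of the Mirandola–Zémor theorem on products of codes [13].

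## 2. Preliminaries and proof of Theorem A

Write $U|F$ for the projection of $U$ to $\mathbb C^F$, and $U_F$ for the subspace of vectors supported in $F$. Their matroids are $M|F$ and $M/F^c$.

The space $\mathrm{St}(U)=\{\alpha:\alpha U\subset U\}$ is spanned by the indicator vectors of the components of $M$. In particular, if $M$ is connected and $\tau U=U$, then $\tau=1$ in $\mathbb T$.

For $w\in\mathbb Q^E$ let $\mathrm{in}_wU=\lim_{\varepsilon\to0}\varepsilon^{-w}U$. It is a direct sum of subspaces supported on the level sets of $w$. Only finitely many such initial spaces occur.

At $(u,v)\in X\times Y$ we always write
$$A=u^{-1}U,\qquad B=v^{-1}V.$$
The logarithmic differentials of both $uv$ and $u/v$ have image $A+B$. For $\tau\in\mathbb T$ put
$$P_\tau=U\cap\tau V,\qquad Q_\tau=U^\perp\cap\tau^{-1}V^\perp=(U+\tau V)^\perp .$$
Then
$$\dim P_\tau-\dim Q_\tau=r+s-n.\tag{2}$$

Let $H=1^\perp$. At a smooth point $\tau$ of a variety $S\subset\mathbb T$, the *conormal space* $\mathcal N_\tau S\subset H$ is the annihilator of all $\dot\tau/\tau$ with $\dot\tau$ tangent to the cone over $S$. Its dimension is $\operatorname{codim}S$.

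**Lemma 1.** Let $S\subset\mathbb T$ be irreducible and let $\tau\in S$ be general. Then $pq\in\mathcal N_\tau S$ for all $p\in P_\tau$ and $q\in Q_\tau$. The same holds if $P_\tau,Q_\tau$ are formed from any fixed pair of subspaces of $\mathbb C^F$, where $F\subset E$, and $pq$ is extended by zero.

*Proof.* The spaces $P_\tau$ form a vector bundle near $\tau$, so $p$ extends to a local section. Differentiating $p\in U$ and $p/\tau\in V$ gives $(\dot\tau/\tau)p\in U+\tau V=Q_\tau^\perp$. The second statement has the same proof. ∎

**Lemma 2.** Let $\emptyset\ne C\subset E$. The set of $\tau$ for which $Q_\tau$ contains a vector with support exactly $C$ is either empty or irreducible of codimension at least $\delta(C)+1$.

*Proof.* The condition says that $\tau|C=b/a$ with $a\in(U|C)^\perp$ and $b\in(V|C)^\perp$ of full support. Projectively, these pairs form an irreducible variety of dimension $|C|-\delta(C)-2$. ∎

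**Lemma 3.** Let $\xi$ be injective, and let $W\subset\mathbb C^E$ be a subspace of dimension $m\ge1$ containing no coordinate vector. Put $W^\xi=\{w\in W:\xi w\in W\}$. If $\dim W^\xi\ge m-1$, then $W=w\,\mathrm{Pol}_{m-1}(\xi)$ for some $w$. This applies in particular if $W=\mathrm{Pol}_1(\xi)\odot W^\xi$.

*Proof.* Let $W_j=\{w:w\,\mathrm{Pol}_j(\xi)\subset W\}$. Multiplication by $\xi$ embeds $W_j/W_{j+1}$ in $W_{j-1}/W_j$. So $W_{m-1}$ contains some $w\neq0$. If $w,\xi w,\dots,\xi^{m-1}w$ were dependent, their span would be $\xi$-stable and would contain a coordinate vector. ∎

**Proof of Theorem A.** The space $L$ is the tangent space of $Z=U\odot V$ at $uv$. This gives the first assertion.

Now let $d=d(U,V)$ be finite. Choose a dense open set $Z^\circ\subset Z$ of smooth points of full support, over which $f$ is a submersion with $d$ points in each fibre. If $u'v'\in Z^\circ$, the tangent space there is $u'V+v'U$. It equals $L$ exactly when $(u',v')\in U_0\times V_0$.

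Hence $\Lambda=U_0\odot V_0$ is the closure of a general fibre of the Gauss map of $Z$, and $d(U_0,V_0)=d$. Over $\mathbb C$, the closure of a general Gauss fibre is a linear space [19].

Projection to $J$ is an isomorphism on $\Lambda$. It is injective on $U_0$ and $V_0$, because $vU_0,uV_0\subset\Lambda$. So $(U_0|J,V_0|J)$ is a square pair of degree $d$, and (1) applies. ∎

## 3. Branching for square pairs

Let $(U,V)$ be square. Its monodromy group is transitive, since $X\times Y$ is irreducible. It is generated by the local monodromies around irreducible hypersurfaces $\Delta\subset\mathbb P^{n-1}$; here and below, these include all conjugates. Call $\Delta$ a *branch component* if its local monodromy is nontrivial. Since $f$ need not be proper, we must exclude branching at infinity.

**Proposition 4.** Let $\Delta$ be a branch component and let $z_0\in\Delta$ be general.

(a) We have $z_0\in\mathbb T$. Every ramification point of $f$ over $z_0$ is a *fold*, with local form $(y_1^2,y_2,\dots)$. The local monodromy is a product of disjoint transpositions, one for each fold.

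(b) Let $\eta$ span $\mathcal N_{z_0}\Delta$ and let $C$ be its support. At each fold, $A+B=\eta^\perp$ and $A\cap B=\operatorname{span}(1,x)$ for some $x$. The set $C$ is tight, $x$ is nonconstant on $C$, and every level set of $x$ meeting $C$ is tight.

(c) If the pair is primitive, then $\Delta$ is the only branch component. Its general fold is $(u,u/\tau)$, where $\tau=b/a$ and $a\in U^\perp$, $b\in V^\perp$, $u\in P_\tau$ are general; there $\eta=ua$. Conversely, if $C=E$ and $x$ is injective, then the pair is primitive.

*Proof.* Take a general arc $z(\varepsilon)$ transverse to $\Delta$, and a Puiseux solution of $uv=z(\varepsilon)$:
$$u=\varepsilon^w(\bar u+o(1)),\qquad v=\varepsilon^{w'}(\bar v+o(1)).$$
Here $\bar u\in\mathrm{in}_wU$ and $\bar v\in\mathrm{in}_{w'}V$ have full support. Monodromy sends it to a solution $(u',v')$ with leading coefficients $e^{2\pi iw}\bar u$ and $e^{2\pi iw'}\bar v$. Suppose that this is a different point of $X\times Y$. Then $1$ and $u'/u=v/v'$ are linearly independent, so
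$$\dim(u^{-1}U\cap v'^{-1}V)\ge2.\tag{3}$$

*Step 1: $\Delta$ is not a coordinate hyperplane.* Otherwise $\bar u\bar v$ is a general point of $\mathbb C^E$. It is therefore a regular value of multiplication on $\mathrm{in}_wU\times\mathrm{in}_{w'}V$, and $\bar u^{-1}\mathrm{in}_wU\cap\bar v^{-1}\mathrm{in}_{w'}V$ has dimension one. Since $e^{2\pi iw'}$ preserves $\mathrm{in}_{w'}V$, this contradicts the limit of (3). So $z_0\in\mathbb T$ and $w'=-w$.

*Step 2: $w$ is constant.* Suppose that $w$ has $k\ge2$ level sets. The cone over $\Delta$ lies in $\mathrm{in}_wU\odot\mathrm{in}_{-w}V$, which has dimension at most $n+1-k$. So $k=2$. If $F$ is the level set on which $w$ is larger, the cone equals
$$(U|F\odot V_F)\times(U_{F^c}\odot V|F^c).$$
One factor is a hypersurface and the other fills its ambient space. Exchanging $U$ with $V$ and $F$ with $F^c$ if necessary, assume that the first is the hypersurface. Projecting to $C_1\subset F$ and to nonempty $C_2\subset F^c$ gives
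$$r_M(C_1)+r_{N/F^c}(C_1)\ge|C_1|,\qquad r_{M/F}(C_2)+r_N(C_2)\ge|C_2|+1 .$$
Also $r_N(C_1\cup C_2)\ge r_{N/F^c}(C_1)+r_N(C_2)$. Together with the independence of $(U,V)$ on subsets of $F$, this shows that $(\mathrm{in}_wU,V)$ is square. By (2) and Lemma 2, the set
$$\Sigma=\{\tau:\dim(\mathrm{in}_wU\cap\tau V)\ge2\}$$
has codimension at least two.

Multiply the spaces in (3) by $\varepsilon^{-w}$ and let $\varepsilon\to0$. Since $e^{2\pi iw}$ preserves $\mathrm{in}_{2w}U=\mathrm{in}_wU$, we obtain $\bar u/\bar v\in\Sigma$.

On $\mathrm{in}_wU\times\mathrm{in}_{-w}V$, division has the same rank as multiplication, so its image is a hypersurface. The pairs with quotient in $\Sigma$ therefore form a set of dimension at most $n$. This set is stable under the two-dimensional group of blockwise scalings that preserve the product. Its products thus form a set of dimension at most $n-2$, which misses the general point $z_0$. This is a contradiction.

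So every solution moved by monodromy converges to a ramification point in $X\times Y$.

*Step 3: proof of (b).* A ramification point $(u,v)$ over $z_0$ is a general point of a component $R$ of the ramification divisor that dominates $\Delta$. The map $R\to\Delta$ is étale there. Hence $A+B=\eta^\perp$ and $\dim(A\cap B)=2$.

Put $\tau=u/v$, and let $S$ be the closure of the image of $R$ under division. Since $P_\tau=u(A\cap B)$, the general fibre of $R\to S$ has dimension at most one. So $\mathcal N=\mathcal N_\tau S$ has dimension at most two.

Apply Lemma 1 to $(U|C,V|C)$ and $q=\eta/u$. By (2), the corresponding space $P$ has dimension at least $\delta(C)+1$. Hence $C$ is tight, $\dim\mathcal N=2$, and $\mathcal N$ contains $\eta$ and is supported in $C$.

Let $F$ be a level set of $x$, with value $x_F$. Apply Lemma 1 to $(U_{F^c},V_{F^c})$ and $p=(x-x_F)u$, which has support $F^c$. By (2), the corresponding space $Q$ has dimension at least $\delta(F)$. So $\mathcal N$ has a subspace of dimension $\delta(F)\ge1$ vanishing on $F$. This forces $C\not\subset F$. If $F$ meets $C$, the subspace omits $\eta$, so $\delta(F)=1$.

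*Step 4: proof of (a).* The logarithmic differential $(\dot u,\dot v)\mapsto\dot u/u+\dot v/v$ has kernel spanned by $(xu,-xv)$ and image $\eta^\perp$. Move $(u,v)$ in the direction $(\alpha u,\alpha'v)$, with $\alpha\in A$ and $\alpha'\in B$. The derivative of the Jacobian determinant is a fixed nonzero multiple of $\langle\eta x,\alpha-\alpha'\rangle$.

By (b), $\eta x\notin\mathbb C\eta$, so some such derivative is nonzero. The Jacobian therefore vanishes to order one along $R$, and the point is a fold.

*Step 5: proof of (c).* If the pair is primitive, then $C=E$ by (b). Since $S$ has codimension two, Lemma 2 identifies it with the closure of $\{b/a\}$. By dimension, the general fibre of $R\to S$ is dense in $\mathbb PP_\tau$. This determines $R$, and $\eta/u$ spans $Q_\tau=\mathbb Ca$.

Conversely, let $x$ be injective and let $F$ be tight with $|F|\ge2$. Then $\dim(A|F\cap B|F)\ge2$, so $A|F+B|F\ne\mathbb C^F$. Hence $\eta$ is supported in $F$. If $C=E$, this gives $F=E$. ∎

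## 4. Critical points

Let $n\ge2$ and let $M$ be connected. For $\omega\in H$ put
$$\mathrm{Cr}_U(\omega)=\{u\in X:\omega\perp u^{-1}U\}.$$
These are the critical points of $\sum\omega_e\log u_e$. When $\omega$ has full support, they form the fibre of $f_{U,U^\perp}$ over $\omega$, and $\mathrm{Cr}_{U^\perp}=\omega/\mathrm{Cr}_U$.

Dropping any coordinate $e_0$ is injective on $U$ and $U^\perp$, and identifies $H$ with $\mathbb C^{E-e_0}$. The resulting pair has $\delta=\lambda_M$, so it is square. Thus Section 3 applies to the cover $\mathrm{Cr}_U$ of $H$, which has degree $\beta(M)$ [14].

Near a general $\omega$ we regard critical points as branches of algebraic functions. Each branch has Zariski dense image in $X$. We use only finitely many relations among branches, so we may assume that those holding at $\omega$ hold identically.

**Lemma 5.** Let $\nabla\subset H$ be a branch component for $\mathrm{Cr}_U$, with local monodromy $\gamma$. At a general $\omega_0\in\nabla$, choose $x$ so that the tangent space of $\nabla$ is $H\cap x^\perp$.

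(a) The vector $x$ takes at least three values, and each of its level sets has $\lambda_M=1$. If $x$ is injective, then $M$ is 3-connected and $\nabla$ is the only branch component.

(b) The arc $\omega_0(1-\varepsilon x^2)$ lies in $H$ and is transverse to $\nabla$. Along it, $\gamma$ multiplies each critical point by $1$, $\rho$ or $\rho^{-1}$, where
$$\rho=\frac{1+\sqrt\varepsilon\,x}{1-\sqrt\varepsilon\,x}.$$

*Proof.* Apply Proposition 4(a) for each choice of $e_0$. It shows that $\omega_0$ has full support.

Let $(u,a)$ be a fold over $\omega_0$. A kernel vector satisfies $\dot ua+u\dot a=0$. Thus $x'=\dot u/u$ satisfies $x'u\in U$ and $x'a\in U^\perp$. It follows that $x'$ annihilates $aU+uU^\perp$, the tangent space of $\nabla$. So $\operatorname{span}(1,x')=\operatorname{span}(1,x)$.

After dropping $e_0$, the vector $\eta$ of Proposition 4 is $\omega_0(x-x_{e_0})$. Since $e_0$ is arbitrary, (a) follows from Proposition 4(b),(c).

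The curve $(u(1+tx),a(1-tx))$ passes through the fold in the kernel direction and maps to $\omega_0(1-t^2x^2)$. A local equation of $\nabla$ vanishes on it to order exactly two. This proves (b). ∎

As $\omega_0$ varies, these arcs fill a neighbourhood, so (b) is an identity of branches. We call $\rho$, which is defined up to inversion, the *root* of $\gamma$. It has infinite order and satisfies $\gamma\rho=\rho^{-1}$. Crucially, it depends only on $\nabla$ and not on $U$. The root of a conjugate $g\gamma g^{-1}$ is $g\rho$.

Call $(U,V)$ *admissible* if $n\ge2$, both $M$ and $N$ are connected, and they have no common 2-separation.

**Lemma 6.** Let $(U,V)$ be admissible and $\omega$ general. Suppose that $y=u'/u=v'/v\ne1$, with $u,u'\in\mathrm{Cr}_U$ and $v,v'\in\mathrm{Cr}_V$. Then $y$ is injective. Moreover, the two covers share a branch component whose vector $x$ is injective.

*Proof.* Suppose that monodromy fixes $y$. By transitivity, $y\,\mathrm{Cr}_U=\mathrm{Cr}_U$. So $y$ has finite order and is independent of $\omega$. Then $yU=U$, whence $y=1$, a contradiction.

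So some local monodromy $\gamma$ moves $y$. It acts nontrivially on both covers. By Lemma 5(a), a level set of $x$ with two or more elements would be a common 2-separation. Hence $x$ is injective.

By Lemma 5(b),
$$\gamma y/y=\rho^j=1+2j\sqrt\varepsilon\,x+\cdots\qquad\text{with }j\ne0 .$$
An identity $y_e=y_{e'}$ would also hold for $\gamma y$, and would give $x_e=x_{e'}$. ∎

The next lemma links Hadamard fibres to critical points for a *general* $\omega$.

**Lemma 7.** Let $n\ge2$ and let $M$, $N$, $M\odot N$ be connected. Then $A\cap B=\mathbb C1$ on a dense open subset of $X\times Y$. Over that subset, the vector bundle
$$\mathcal W=\{(u,v,\omega):\omega\perp A+B\}$$
dominates $H$.

*Proof.* First suppose that $E$ is a circuit of $M\odot N$, with $M,N$ not necessarily connected. Then $n=r+s$. Generically $\dim(A+B)=n-1$, so $A\cap B=\mathbb C1$.

Let $D_{U,V}(\tau)$ be the determinant of a basis of $U$ together with $\tau$ times a basis of $V$. It is multiaffine, and its monomials are indexed by the common bases of $N$ and $M^*$. Its zero set in $\mathbb T$ is $\{Q_\tau\ne0\}$. By Lemma 2 this is an irreducible hypersurface, so it equals $\overline{X/Y}$.

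We claim that the base polytopes of $N$ and $M^*$ have a common relative interior point. Otherwise a separating functional gives a nonconstant $w$ with
$$\max\nolimits_M w+\max\nolimits_N w-\textstyle\sum_ew_e\le0,$$
where the maxima are taken over bases. By the greedy algorithm, the left side is $\int_{\min w}^{\max w}\delta(\{w>t\})\,dt$, which is positive. This proves the claim.

By Edmonds' matroid intersection theorem, the Newton polytope of $D_{U,V}$ is the intersection of these two polytopes. By the claim, its direction space is $(\mathrm{St}\,U+\mathrm{St}\,V)^\perp$. If $1_F\in A+B$ generically, then $\overline{X/Y}$ is invariant under scaling the coordinates in $F$, so $D_{U,V}$ is homogeneous in those coordinates. Thus, for circuits,
$$1_F\in A+B\text{ generically}\ \Longrightarrow\ 1_F\in\mathrm{St}\,U+\mathrm{St}\,V.\tag{4}$$

Now consider the general case. Any two elements lie in a circuit of $M\odot N$. So $A\cap B=\mathbb C1$ generically, and $\dim\mathcal W=n-1=\dim H$.

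Suppose that $\mathcal W$ does not dominate $H$. Then every $\omega$ in its image has infinitely many critical points, on $X$ say. These contain an arc leaving $\mathbb T$, with a nonconstant valuation vector $w$. The limit of $u^{-1}U$ along the arc contains $1_F$ for each level set $F$ of $w$. So $\omega\perp1_F$. By irreducibility, a single proper nonempty $F$ works on all of $\mathcal W$.

Therefore $1_F=\alpha+\alpha'$ with $\alpha\in A$ and $\alpha'\in B$, for general $(u,v)$. On each circuit this decomposition is unique up to adding scalars. By (4), every difference $\alpha_e-\alpha_{e'}$ is independent of $(u,v)$. So $\alpha\in\mathrm{St}\,U=\mathbb C1$. Likewise $\alpha'\in\mathbb C1$, a contradiction. ∎

## 5. Coincidences of critical points

**Proposition 8.** Let $(U,V)$ be admissible and $\omega\in H$ general. Suppose that $\tau\in\mathbb T$ and that $I=\mathrm{Cr}_U\cap\tau\,\mathrm{Cr}_V$ has at least two elements. Then one of the following holds:

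- (a) $U=\tau V$;
- (b) $(U,V)$ is an RS pair;
- (c) $|I|=\dim P_\tau=\dim Q_\tau=2$.

*Proof. Step 1: $P_\tau\odot Q_\tau$ is linear.* The point $\tau$ is the value of a branch $u(\omega)/v(\omega)$. Let $S$ be the Zariski closure of the image of this branch. Since $\omega\perp A+B$, we have $\omega\in\mathcal N_\tau S$.

The conormal bundle of $S$ has dimension $n-1$. So the injective map $\omega\mapsto(\tau(\omega),\omega)$ has open image in it.

Write $P=P_\tau$, $Q=Q_\tau$ and $\Lambda=\mathcal N_\tau S$. Directly from the definitions, the fibre of $f_{P,Q}$ over $\omega$ is $\{(p,\omega/p):p\in I\}$. The same description holds at nearby points of $\Lambda$. Together with Lemma 1, this gives
$$P\odot Q=\Lambda,\qquad d(P,Q)=|I|,\qquad\dim\Lambda=\dim P+\dim Q-1 .$$
In particular $\dim P,\dim Q\ge2$. Since $\Lambda\subset H$, none of $\Lambda,P,Q$ contains a coordinate vector.

If $S$ is a point, then (a) holds, because the branches $u(\omega)$ and $v(\omega)$ have dense images. So assume that $\dim\Lambda\le n-2$.

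*Step 2: $(P,Q)$ is an RS pair.* Projecting to a basis of $M(\Lambda)$ turns $(P,Q)$ into a square pair of degree at least two. By Proposition 4, it has a fold.

Near the fold there are distinct points with $p_1q_1=p_2q_2$, where $(p_1,q_1)$ ranges over an open set. By semicontinuity, $\dim(q_2P\cap p_1Q)\le2$. So $q_2P+p_1Q$ has codimension at most one in $\Lambda$.

The ratio $y=p_2/p_1=q_1/q_2$ is injective by Lemma 6, and
$$y\,(q_2P+p_1Q)=q_1P+p_2Q\subset\Lambda .$$
By Lemma 3, $\Lambda\sim\mathrm{Pol}_{\dim\Lambda-1}(y)$. So the $n$ coordinate functionals lie on a rational normal curve in $\mathbb P\Lambda^*$, with parameters $y_e$.

A rational normal curve in $\mathbb P^j$ is determined by any $j+3$ of its points. Since $n\ge\dim\Lambda+2$, all the vectors $y$ are Möbius transforms of one injective $\xi$.

Write $y=\ell_2/\ell_1$, where $\ell_1,\ell_2$ is a basis of $\mathrm{Pol}_1(\xi)$. Then $p_1/\ell_1\in P^\xi$. Hence $P=\mathrm{Pol}_1(\xi)\odot P^\xi$, and likewise for $Q$. By Lemma 3,
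$$P=p\,\mathrm{Pol}_k(\xi),\qquad Q=q\,\mathrm{Pol}_l(\xi),\qquad k,l\ge1 .$$
If $k=l=1$, then (c) holds. So assume that $h=k+l-2\ge1$.

*Step 3: $\xi$ is constant along $S$, up to Möbius transformations.* Choose $p,q,\xi$ holomorphically on a small open subset of the cone over $S$. For $\sigma\in\Lambda^\perp$, let a dot denote the derivative in the tangent direction $\sigma\tau$.

Let $\tilde p,\tilde q$ be local sections of $P,Q$. Differentiating $\tilde p\in U$, $\tilde q\in U^\perp$, $\tilde p/\tau\in V$ and $\tau\tilde q\in V^\perp$ gives
$$\langle\dot{\tilde p},\dot{\tilde q}\rangle=0=\langle\dot{\tilde p}-\sigma\tilde p,\ \dot{\tilde q}+\sigma\tilde q\rangle .$$
Hence
$$\langle\sigma,\ \dot{\tilde p}\tilde q-\tilde p\dot{\tilde q}\rangle=\langle\sigma^2,\tilde p\tilde q\rangle .$$
Apply this to $(p\xi^{i+1},q\xi^j)$ and to $(p\xi^i,q\xi^{j+1})$, for $i<k$ and $j<l$, and subtract. We get
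$$\langle pq\sigma\,\xi^t,\ \dot\xi\rangle=0\qquad(0\le t\le h).\tag{5}$$

Put $c_e=\prod_{e'\ne e}(\xi_e-\xi_{e'})^{-1}$. By Lagrange interpolation,
$$\mathrm{Pol}_j(\xi)^\perp=c\,\mathrm{Pol}_{n-2-j}(\xi).\tag{6}$$
So the vectors $\sigma$ correspond linearly to the polynomials $a$ of degree at most $m=n-4-h$, through $pq\sigma=c\,a(\xi)$. Write $\dot\xi_a$ for the corresponding derivative of $\xi$. Define the bilinear form
$$\Phi(a,b)=\langle c\,b(\xi),\ \dot\xi_a\rangle\qquad(\deg a\le m,\ \deg b\le m+h),$$
and let $\Phi_{i,j}$ be its values on monomials. Polarising (5) in $a$ gives
$$\Phi_{i,j+t}=-\Phi_{j,i+t}\qquad(0\le i,j\le m,\ 0\le t\le h).$$

Taking $i=j$ shows that $\Phi_{i,j}=0$ whenever $0\le j-i\le h$. For the other entries, use $\Phi_{i,j}=-\Phi_{j,i}$ if $j<i$, and $\Phi_{i,j}=-\Phi_{j-h,i+h}$ if $j-i>h$. Since $h\ge1$, each move strictly decreases the distance from $j-i$ to the interval $[0,h]$. Hence $\Phi=0$.

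By (6), $\dot\xi\in\mathrm{Pol}_2(\xi)$ for every $\sigma$. These are the infinitesimal Möbius transformations. So all cross-ratios of $\xi$ are constant, and we may take $\xi$ itself to be constant.

*Step 4: conclusion.* As $\tau$ varies, the spaces $P_\tau$ contain the values $u(\omega)$, so their union is dense in $U$. Hence $U=\mathrm{Pol}_1(\xi)\odot U^\xi$. The spaces $\tau^{-1}P_\tau$ give the same statement for $V$. Neither $M$ nor $N$ has a coloop, so Lemma 3 gives (b). ∎

**Proposition 9.** Under the hypotheses of Proposition 8, either $V\sim U$, or $V\sim U^\perp$, or $(U,V)$ is an RS pair.

*Proof.* Suppose not. The pair $(U,V^\perp)$ is also admissible, and by (6) it is not RS. Applying Proposition 8 to both pairs, we find:

(∗) no translate of $\mathrm{Cr}_V$ or of $\mathrm{Cr}_V^{-1}$ meets $\mathrm{Cr}_U$ in three or more points.

By Lemmas 6 and 5(a), $M$ and $N$ are 3-connected, and the two covers have the same unique branch component. Let $\rho$ be the root of one local monodromy.

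*Case 1: some local monodromy $\gamma_1$ has $\gamma_1\rho\ne\rho^{\pm1}$.* Its root $\rho_1$ is then different from $\rho^{\pm1}$. Choose $u$ with $u,u\rho\in\mathrm{Cr}_U$. Then
$$\gamma_1u=u\rho_1^i,\qquad\gamma_1(u\rho)=u\rho\rho_1^j,\qquad i,j\in\{0,\pm1\},$$
so $\gamma_1\rho=\rho\rho_1^{j-i}$. After possibly inverting $\rho_1$, we have $j-i<0$. Thus $i=1$ or $j=-1$. So $\mathrm{Cr}_U$ contains a translate of $\{1,\rho,\rho_1\}$ or of its inverse.

Since $\rho_1$ has infinite order, the exponent $j-i$ is the same for $V$. So $\mathrm{Cr}_V$ also contains such a translate. This contradicts (∗).

*Case 2: monodromy preserves $\{\rho^{\pm1}\}$.* Then every root is $\rho^{\pm1}$, so $\mathrm{Cr}_U\subset u\rho^{\mathbb Z}$. Monodromy acts transitively on this finite set through isometries of $\mathbb Z$. Hence $\beta(M)=2$, and likewise $\beta(N)=2$.

By Oxley [17], the only 3-connected matroids with $\beta=2$ are the four-point line and $M(K_4)$. For the four-point line, Proposition 8(c) gives $U=P_\tau=\tau V$, a contradiction.

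So $M$ and $N$ are both isomorphic to $M(K_4)$, and $E$ is a circuit of $M\odot M$. By Lemma 7, a general pair of points of $X$ is the pair of critical points of a general $\omega$. Hence $\overline{X/X}$ is the closure of the set of values of $\rho^{\pm1}$. So is $\overline{Y/Y}$.

The polynomials $D_{U,U}$ and $D_{V,V}$ from the proof of Lemma 7 thus have the same zeros in $\mathbb T$. They are multiaffine and have no monomial factor, so they are proportional.

Their missing cubic monomials correspond to the four triangles and the four stars of $K_4$. Two of these eight triples share exactly one edge if and only if they are of the same kind. Therefore $N=M$ or $N=M^*$. Regular matroids are uniquely representable, so $V\sim U$ or $V\sim U^\perp$, a contradiction. ∎

## 6. Proofs of Theorems B and C

For an RS pair with $r+s-1\le n$, the map $f$ is multiplication of polynomials. Its general fibre consists of the choices of $r-1$ roots of a general polynomial of degree $r+s-2$. This gives the stated degree and group. In particular, we may assume that $n\ge2$.

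**Proof of Theorem B.** Lemma 7 gives $r+s-1\le n$, so the RS case is done. The case $V\sim U^\perp$ is [14]. Assume that neither holds.

Choose a general $(u,v,\omega)\in\mathcal W$ and put $z=uv$. By Lemma 7, $\omega$ is general in $H$. At every point of $f^{-1}(z)$, the space $A+B$ is the logarithmic tangent space of the image at $z$, so $\omega$ annihilates it. Thus the fibre is in bijection with
$$\mathrm{Cr}_U\cap z\,\mathrm{Cr}_V^{-1}=\mathrm{Cr}_U\cap(z/\omega)\,\mathrm{Cr}_{V^\perp}.$$

Apply Propositions 8 and 9 to $(U,V^\perp)$. The first gives $d\le2$. The second shows that $d=2$ forces $V\sim U$.

Conversely, suppose that $V\sim U$, and rescale so that $V=U$. The pair is not RS, so $r\ge2$. The swap $(u,v)\mapsto(v,u)$ then shows that $d\ge2$. ∎

**Proof of Theorem C.** Assume that the pair is not RS. Connectedness gives $r,s\le n-1$, so $n\ge3$. The identity
$$\lambda_M(F)+\lambda_N(F)=\delta(F)+\delta(F^c)-1\tag{7}$$
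shows that the pair is admissible.

The $\delta$-function of $(U^\perp,V^\perp)$ is $F\mapsto\delta(F^c)-1$. Hence $M^*\odot N^*$ is uniform of rank $n-2$, and so is connected. By Lemma 7, the spaces $aU\cap bV=aP_{b/a}$, for general $a\in U^\perp$ and $b\in V^\perp$, sweep out a dense subset of $H$.

Let $z_0$ be a general point of a branch component. By Proposition 4(c) and the previous paragraph, the conormal vector $\eta$ at $z_0$ is general in $H$.

Suppose that $(u_1,v_1)$ and $(u_2,v_2)$ are distinct folds over $z_0$. By Proposition 4(b), all four vectors are critical points for $\eta$. Put $\tau=u_1/v_2=u_2/v_1$. Then $u_1,u_2\in\mathrm{Cr}_U\cap\tau\,\mathrm{Cr}_V$. Alternative (c) of Proposition 8 contradicts (2). Therefore $U=\tau V$.

If $V\not\sim U$, it follows that every nontrivial local monodromy is a transposition. A transitive group generated by transpositions is $S_d$.

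Otherwise rescale so that $V=U$. Then $\tau=1$, so two distinct folds over $z_0$ are swaps of one another. The pair is not RS, so $r\ge3$, and the diagonal of $X\times X$ has codimension at least two. Hence there are exactly two folds over $z_0$.

Label a general fibre by $\pm e_1,\dots,\pm e_{d/2}$, with the swap acting as negation. The monodromy group is transitive and is generated by reflections in vectors $e_i\pm e_j$. These generators define a connected graph on the indices. After sign changes, a spanning tree gives ordinary transpositions, which generate $S_{d/2}$. Transitivity forces a further reflection in some $e_i+e_j$. So the group is $W(D_{d/2})$. ∎

## 7. Proof of Theorem D

Orient $G$, and let $U\subset\mathbb C^E$ be the space of vectors $(p_i-p_j)_{ij\in E}$. Its matroid $M$ is the graphic matroid of $G$.

In the isotropic coordinates $x\pm\sqrt{-1}\,y$, the squared edge lengths are $uv$ with $u,v\in U$, and reflection is the swap. The pair $(U,U)$ is square, its tight sets are the edge sets of Laman subgraphs, and $d(U,U)=2c(G)$; see [3, 4]. If $G$ is solvable by radicals, then a solution of $uv=z$ lies in a radical extension of $\mathbb C(z)$, so the monodromy group of $f_{U,U}$ is solvable.

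**Lemma 10.** Let $(U,U)$ be any primitive pair with $r\ge3$. Then $M*M\ge6$. If $M$ is graphic, then $M*M\ge14$.

*Proof.* Keeping two terms of the recursion in [4, Theorem 1.4] gives, for square pairs on at least two elements,
$$M_1*N_1\ge(M_1/e)*(N_1\setminus e)+(M_1\setminus e)*(N_1/e).\tag{8}$$

Let $K\subsetneq E$ be independent in $M$, and let $K=I\sqcup J$ with $I,J\neq\emptyset$. The pair $(M/I\setminus J,\ M/J\setminus I)$ has $\delta$-function
$$F\mapsto\tfrac12\big(\delta(F\cup I)+\delta(F\cup J)-|K|\big).\tag{9}$$
Suppose that (9) is positive for all such $I,J$ and all nonempty $F\subset E\setminus K$.

If $(M_1/e,N_1\setminus e)$ is independent and $e$ is a loop of neither $M_1$ nor $N_1$, then $(M_1,N_1)$ is independent. So all the pairs met while removing $K$ one element at a time, according to such a partition, are independent. Their rank sums exceed their sizes by at most one, so they are square. By (1) and (8),
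$$M*M\ge2^{|K|}-2 .$$

Both $\delta$-terms in (9) are at least $2$, by primitivity. Any independent triple $K$ therefore gives the first bound.

Now let $M$ be graphic. The graph has no triangle, since triangles are tight. If all degrees are at most three, the edge count and Mantel's theorem force the graph to be $K_{3,3}$, for which $M*M=16$ [3].

Otherwise let $K$ consist of four edges at one vertex, with $|I|\ge2$ say. We must exclude $\delta(F\cup I)=\delta(F\cup J)=2$, so suppose that this holds.

An edge set with $\delta=2$ and at least three edges has no bridge, since deleting a bridge would leave a forbidden tight set. It is also connected, since $\delta$ is additive over components and each component has $\delta\ge2$.

Thus $F\cup I$ has no bridge, so every leaf of the star $I$ is a vertex of $F$. This rules out $|F|=|J|=1$. Hence $F\cup J$ has at least three edges, is connected, and contains both ends of every edge of $I$. Therefore $\delta(F\cup K)=2-|I|\le0$, a contradiction. ∎

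### The primitive case

Suppose that $(U,U)$ is primitive. By (7), $M$ is connected. It has rank $r\ge3$ on $2r-1$ elements and is graphic, so it is not uniform. Hence the pair is not RS.

By Theorem C, the monodromy group is $W(D_{c(G)})$, which acts on the realisations as $S_{c(G)}$. This proves part 2. Lemma 10 gives $c(G)\ge7$, which proves part 1 in this case.

### The non-primitive case

Let $G$ be 3-connected, so that $M$ is 3-connected. Partition $E$ into tight sets $F_1,\dots,F_m$, with $m\ge2$ as small as possible. Since the pair is not primitive, we may assume that $|F_1|\ge2$. Tight sets have odd size, so $m\ge3$.

Put $r_i=r_M(F_i)$ and $F_J=\bigcup_{i\in J}F_i$. For $u\in U$ of full support, define
$$U(u)=\Big\{y\in\mathbb C^m:\ \sum_iy_i1_{F_i}u\in U\Big\}.$$

Take $(u,v)$ general, and regard $\mathbb C^m$ as the space of vectors constant on each $F_i$. The map $(y,y')\mapsto(yu,y'v)$ embeds the Hadamard map of $(U(u),U(v))$ in the restriction of $f$ to a coset of a subtorus. This coset passes through the general point $uv$. So the monodromy group of the new pair is a subquotient of that of $f$. We show that it is $S_{d'}$ with $d'\ge6$.

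*Step 1: the new pair is primitive.* The space $U(u)$ is isomorphic to the kernel of
$$U\to\bigoplus_i(U|F_i)\big/\mathbb C\,(u|F_i).\tag{10}$$
So its dimension is at least $r'=r-\sum(r_i-1)=(m+1)/2$. Since $U(u)\cap U(v)\subset A\cap B=\mathbb C1$, its dimension is exactly $r'$, and (10) is onto.

The map (10) is the differential of restriction to $\prod\mathbb P(U|F_i)$. Hence the restrictions of $u$ form a general point of this product. So $U(u)$ is cut out of $U$ by $r_i-1$ general linear forms in the coordinates of each $F_i$.

By Rado's theorem, $U(u)$ and $U(v)$ have the same matroid $M'$, with
$$r_{M'}(J)=\min_{J'\supset J}\Big(r_M(F_{J'})-\sum_{i\in J'}(r_i-1)\Big).$$
Consequently
$$2r_{M'}(J)-|J|=\min_{J'\supset J}\big(\delta(F_{J'})+|J'|-|J|\big).$$
By minimality of $m$, the set $F_J$ is not tight when $2\le|J|<m$. So the new pair is primitive. By (7), $M'$ is 3-connected.

*Step 2: $r'\ge3$ and $U(u)\not\sim U(v)$.* Let $\tilde U$ consist of those $\tilde u\in U$ with $\tilde u|F_i=y_i\,(u|F_i)$ for some scalars $y_2,\dots,y_m$. Put $\pi(\tilde u)=(y_2,\dots,y_m)$.

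Since (10) is onto, $\dim\tilde U=r'+r_1-1$. The kernel of $\pi$ is $U_{F_1}$, which has dimension $r_1-\lambda_M(F_1)\le r_1-2$. Therefore
$$r'+1\le\dim\pi(\tilde U)\le m-1=2r'-2 .\tag{11}$$
So $r'\ge3$ and $m\ge5$. Hence $M'/1$ is connected. It is the matroid of
$$W=\pi\{\tilde u\in\tilde U:\tilde u|F_1=0\},$$
a space of dimension $r'-1$.

Let $\tilde u\in\tilde U$ have full support. Projecting $U(\tilde u)$ to the coordinates $2,\dots,m$ and multiplying by $\pi(\tilde u)$ gives $W+\mathbb C\pi(\tilde u)$. Under this map, the subspace $y_1=0$ goes onto $W$.

An equivalence $U(\tilde u)\sim U(u)$ therefore induces a diagonal map preserving $W$. That map is scalar, because $M'/1$ is connected. It follows that $\pi(\tilde u)\in W+\mathbb C\pi(u)$. By (11), this fails for general $\tilde u\in\tilde U$.

Suppose that $U(u)\sim U(v)$ held for general $(u,v)$. Then the spaces $U(\cdot)$ would all be equivalent on a dense open subset of $U$. That subset contains $u$, and hence a general point of $\tilde U$. This is a contradiction, so $U(u)\not\sim U(v)$.

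*Step 3: conclusion.* The spaces $U(u)$ and $U(v)$ have equal dimension and are inequivalent, so they do not form an RS pair. By Theorem C, their monodromy group is $S_{d'}$ with $d'=M'*M'$. By Lemma 10, $d'\ge6$. So the monodromy group of $f_{U,U}$ is not solvable, and Theorem D is proved. ∎
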